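# Global existence and tail estimates for geometric stochastic heat equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the heat flow for loops in a compact Riemannian manifold, driven by space-time white noise. We prove that the solution never explodes if every geodesic of the target has conjugate points. This covers all targets of positive Ricci curvature, in particular spheres and compact semisimple Lie groups. At positive times the $\eta$-Hölder norm has a tail of order at most $\exp(-R^r)$ for every $r<1/\eta$, uniformly in the initial loop.

*Keywords:* geometric stochastic heat equation, regularity structures, non-explosion, Gaussian estimates.

## 1. Introduction

The natural random motion of a loop in a compact Riemannian manifold $M$ is given by
$$\partial_t u=\nabla_x\partial_x u+h(u)+\sum_{i=1}^m\sigma_i(u)\,\xi_i,\qquad x\in\mathbb R/\mathbb Z, \tag{1.1}$$
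where $h$ and the $\sigma_i$ are vector fields and the $\xi_i$ are independent space-time white noises. Funaki [11] studied this equation with spatially smooth noise. With white noise it is singular. Following Hairer [13], Bruned, Gabriel, Hairer and Zambotti [3] constructed its solution up to a possible explosion of the Hölder norm. They left open whether explosion occurs, and conjectured that the Brownian loop measure is invariant for suitable $\sigma$ and $h$. Röckner, Wu, Zhu and Zhu [21] built a stationary process by Dirichlet forms. To our knowledge it has not been identified with the solution of [3].

Global existence for singular equations without damping has advanced quickly. For the generalised parabolic Anderson and sine-Gordon models, see Chandra, de Lima Feltes and Weber [7], Bringmann and Cao [1], and Esquivel and Schwarzfischer [10]. Sauer and Steele [22] treat the scalar generalised KPZ equation in the full subcritical regime, using the comparison principle. Equation (1.1) is a system with a quadratic gradient term, and it has no comparison principle. We know of no earlier proof of non-explosion for it on a sphere of dimension at least two.

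To see the difficulty, zoom in on a length scale $\lambda$ at which $u$ is regular. The noise then has size $\varepsilon=\lambda^{1/2}$. The standard estimate comparing $u$ with the noiseless flow $v$ has the form
$$\|u(t)-v(t)\|\le C\varepsilon\,\|Z\|\,e^{Ct}, \tag{1.2}$$
where $\|Z\|$ is a norm of the enhanced noise. This is useless after a time of order $\log(1/\varepsilon)$, whereas one unit of the original time has become $\varepsilon^{-4}$. Nor does the noiseless flow provide damping. It never increases the maximal speed of a loop, but closed geodesics of arbitrarily high speed are stationary.

We prove that explosion does not occur when every geodesic of $M$ has conjugate points and the $\sigma_i$ span the tangent spaces. More precisely, for $\eta\in(0,1/2)$ and $r<1/\eta$,
$$P\Big(\sup_{t\le s\le t+1}[u(s)]_\eta>R\Big)\le\exp(-R^r)\qquad\text{for }t>0,\ R\ge C(1+t^{-\eta}), \tag{1.3}$$
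where $[\,\cdot\,]_\eta$ is the Hölder seminorm and $C$ does not depend on the initial loop. The exponent for a Brownian loop in $M$ is $1/\eta$. The uniformity in (1.3) is caused by the noise, since closed geodesics rule it out for the noiseless flow.

For the tail exponent we adapt an idea of Cass, Litterer and Lyons [5]. For rough differential equations, they replaced an exponential estimate in a global norm by an estimate in an accumulated local norm. They then used Gaussian isoperimetry to show that the accumulated quantity has much better tails. Here we restart the noiseless flow on short time intervals. Over polynomially long times, the total error in the squared speed is controlled by the sum of the squared local norms of the noise. The same sum counts the intervals on which the noise is unusually large. This is what produces the exponent in (1.3).

Growth is then bounded, but we also need decay. For this we show that the noise rarely lets the loop rest near an unstable geodesic. The loop is therefore forced to move, and motion dissipates energy.

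Other ingredients also have precedents. Comparison with a deterministic evolution is used in [1], and rescaling to a small-noise problem in [9]. The maximum principle for the speed is classical; see [20]. Escape from an unstable equilibrium in logarithmic time goes back to Kifer [17]. Hairer and Rosati [15] use a noise-induced instability of high frequencies for linear equations.

By Myers' argument [19], our hypothesis holds whenever the Ricci curvature is positive. The result thus applies to:

1. the spheres $S^n$, $n\ge2$, that is, to the $O(n+1)$ sigma model on the circle;
2. compact semisimple Lie groups with bi-invariant metrics;
3. all other symmetric spaces of compact type, such as complex projective spaces and Grassmannians.

The $\sigma_i$ need not generate the metric, and no invariant measure needs to be known. We do not settle non-explosion for arbitrary compact targets, nor the invariance of the Brownian loop measure.

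Section 2 fixes notation and recalls the local theory. Section 3 compares the rescaled solution with the noiseless flow over one time step. Section 4 contains the pathwise estimates and Section 5 the Gaussian ones. They are combined in Section 6, where the main result is Theorem 6.2.

## 2. Geometric and analytic concepts and notation

Let $M$ be a closed Riemannian manifold, isometrically embedded in $\mathbb R^d$. Let $\pi:\mathbb R^d\to\mathbb R^d$ be smooth, compactly supported, and equal to the nearest point projection near $M$. Put
$$A=-D^2\pi,\qquad N(v)=A(v)(v_x,v_x),\qquad \tau(v)=v_{xx}+N(v).$$
For a curve $v$ in $M$ we have $\tau(v)=\nabla_xv_x$. The following two conditions are assumed throughout.

**Condition 1.** Every nonconstant geodesic $\mathbb R\to M$ contains a pair of conjugate points.

**Condition 2.** The functions $\sigma_1,\dots,\sigma_m:\mathbb R^d\to\mathbb R^d$ are smooth and compactly supported. At each $y\in M$ their values lie in $T_yM$ and span it.

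Write $\mathbb T_L=\mathbb R/L\mathbb Z$ and fix $\eta\in(0,1/2)$. For functions on $\mathbb T_L$ we use
$$[u]_\eta=\sup_{0<|x-y|\le1}\frac{|u(x)-u(y)|}{|x-y|^\eta},\qquad \|u\|_{C^\eta}=\|u\|_\infty+[u]_\eta .$$

Let $\gamma:\mathbb T_L\to M$ be smooth. The linearisation of $\tau$ at $\gamma$ is
$$\mathcal L z=z_{xx}+DN(\gamma)z,\qquad DN(\gamma)z=(DA(\gamma)z)(\gamma_x,\gamma_x)+2A(\gamma)(\gamma_x,z_x).$$
The Jacobi operator $\mathcal J\psi=\nabla_x^2\psi+R(\psi,\gamma_x)\gamma_x$ acts on tangent fields along $\gamma$ and is self-adjoint in $L^2$. Differentiating $\tau(\pi(\gamma+s\psi))$ at $s=0$ shows that the tangential part of $\mathcal L\psi$ is $\mathcal J\psi$. By duality,
$$(\mathcal L^*\psi)^\top=\mathcal J\psi\qquad\text{for every tangent field }\psi. \tag{2.1}$$
The curve $\gamma$ need not be a geodesic here.

We next recall the local theory, which rests on [12, 4, 6, 2]. Let $\xi^\nu$ be the mollification of $\xi$ at parabolic scale $\nu$, by a fixed non-anticipative mollifier that is even in space. Take the truncated heat kernel to have small support, so that the BPHZ constants do not depend on $L\ge1$.

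**Theorem 2.1** ([3], main theorem and its proof). *Let $h$ be smooth and compactly supported, and let $u_0\in C^\eta(\mathbb T_L,\mathbb R^d)$. As $\nu\to0$, the solutions of*
$$\partial_tu=\tau(u)+h(u)+\sigma(u)\xi^\nu+C^\nu(u)$$
*converge in probability to an adapted Markov process, the BPHZ solution, up to the explosion time $T^*$ of its $C^\eta$ norm. The counterterm has the form*
$$C^\nu=\nu^{-1}V_1+(\log\nu)V_2+V_3+V_4+o(1). \tag{2.2}$$
*The $V_i$ are smooth functions built from $A$ and $\sigma$. The functions $V_1,V_3$ are homogeneous of degree two in $\sigma$, and $V_2,V_4$ of degree four. One can choose $h$ so that solutions started on $M$ stay on $M$.*

**Definition 2.2.** A *solution of* (1.1) is a BPHZ solution on $\mathbb T_1$, started from an $M$-valued loop in $C^\eta$, for a choice of $h$ that preserves $M$.

This includes the canonical solutions of [3], with any additional smooth drift tangent to $M$.

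The BPHZ solution is obtained from a fixed point problem for the BPHZ model $Z=(\Pi,\Gamma)$. The noise symbols $\Xi_i$ have degree $-3/2-\kappa_0$, where $0<\kappa_0<\min(1/100,1/2-\eta)$. As in [12], abstract integration annihilates polynomials. On a time interval $(t_0,t_0+T]$ with $T\le1$, let $\mathcal D=\mathcal D^{7/4,\eta}$ be the usual space of function-like modelled distributions, and put $\mathcal D^-=\mathcal D^{1/4-\kappa_0,\,2\eta-2}$. The problem is
$$U=\mathcal Gu(t_0)+\mathcal PF(U),\qquad F(U)=A(U)(\partial U,\partial U)+h(U)+\sigma(U)\Xi. \tag{2.3}$$
Here $\mathcal G$ lifts the heat flow of the initial condition, and $\mathcal P$ is heat integration from time $t_0$. Whenever (2.3) has a solution, its reconstruction $\mathcal RU$ equals $u$ on that interval.

We use the following estimates from [12, Sections 6 and 7] and [14, Section 3]. They hold for admissible models with a given bound on $[t_0-3,t_0+3]\times\mathbb T_L$.

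* **(R1)** Multiplication is bounded on $\mathcal D$. The expressions $U_0\,\partial U_1\,\partial U_2$, $U_0\Xi_i$ and $U_0$ define bounded multilinear maps from $\mathcal D$ into $\mathcal D^-$. Composition with a smooth function is bounded and Lipschitz on bounded subsets of $\mathcal D$. The constants are proportional to a $C^j$ norm of that function, for a fixed $j$.
* **(R2)** We have $\|\mathcal Gu_0\|_{\mathcal D}\le C\|u_0\|_{C^\eta}$ and $\|\mathcal PF\|_{\mathcal D}\le CT^{\alpha}\|F\|_{\mathcal D^-}$ for some $\alpha>0$.
* **(R3)** For fixed $T$, we have $\sup_t\|\mathcal RU(t)\|_{C^\eta}\le C\|U\|_{\mathcal D}$. Also $|\mathcal RF(\varphi)|\le C\|F\|_{\mathcal D^-}\|\varphi\|_{C^2}$ for test functions supported in a box of bounded size, at a fixed positive distance from $t_0$.
* **(R4)** We have $(\partial_t-\partial_x^2)\mathcal R\mathcal PF=\mathcal RF$. Reconstruction commutes with $\partial$ and with multiplication by Taylor jets of smooth functions.

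Norms are taken as suprema over unit boxes in space, and the constants do not depend on $L$. Indeed, the cited estimates are local, except for convolution with the smooth remainder of the heat kernel, which has Gaussian decay in space.

Below, $C$ and $c$ denote positive constants that may depend on $M,\sigma,h,\eta$ and on a parameter $\kappa$ introduced in Section 4. They never depend on the scale, the starting time or the initial loop.

## 3. Rescaled solutions

Fix a solution of (1.1), a deterministic time $s\ge0$ and a dyadic scale $\lambda=2^{-j}$. Put $\varepsilon=\lambda^{1/2}$ and $L=\varepsilon^{-2}$.

**Lemma 3.1.** *The process $u(s+\lambda^2t,\lambda x)$ is a BPHZ solution on $\mathbb T_L$, with $\sigma$ replaced by $\varepsilon\sigma$ and $h$ replaced by a function $h_\varepsilon$. For every $j$ we have $\|h_\varepsilon\|_{C^j}\le C_j\varepsilon^2$.*

*Proof.* The field $\lambda^{3/2}\xi(s+\lambda^2t,\lambda x)$ is a white noise. Rescaling the mollified equation gives this noise, mollified at scale $\nu/\lambda$, with coefficient $\varepsilon\sigma$. The drift becomes $\lambda^2(h+C^\nu)$. Subtract the counterterm (2.2) for the coefficient $\varepsilon\sigma$ and the scale $\nu/\lambda$. As $\nu\to0$, what remains converges to
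$$h_\varepsilon=\lambda^2h+\lambda^2(\log\lambda)V_2+(\lambda^2-\lambda)V_3. \qquad\square$$

Until the end of Section 5, the symbols $u$, $\xi$, $Z$ and $T^*$ refer to the rescaled equation. We write $(\mathcal F_t)$ for the filtration of its noise.

**Definition 3.2.** Let $\#\mathfrak s$ be the number of noises in a symbol $\mathfrak s$. The *local norm* $Y(t_0)$ is the smallest $Y\ge1$ such that the following hold on $[t_0-3,t_0+3]\times\mathbb T_L$:

* the model norm of $\Pi\mathfrak s$ is at most $Y^{\#\mathfrak s}$ whenever $\#\mathfrak s\ge1$;
* the model norm of the entry of $\Gamma$ from $\mathfrak s$ to $\mathfrak s'$ is at most $Y^{\#\mathfrak s-\#\mathfrak s'}$ whenever $\#\mathfrak s'<\#\mathfrak s$.

The remaining components of the model are deterministic polynomials.

The next lemma is the only place where (R1)–(R4) are used. The point of (3.2) is that its error is quadratic in the size of the noise.

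**Lemma 3.3.** *There is $a\in(0,1/3]$, with $1/a$ an integer, for which the following holds. Suppose $t_0<T^*$ and $[u(t_0)]_\eta\le3$.*

*(i) The solution $v$ of $\partial_tv=\tau(v)$, $v(t_0)=u(t_0)$, exists on $[t_0,t_0+3a]$ and takes values in $M$. On $[t_0+a/2,t_0+3a]$ each of its derivatives is bounded by a constant, and $|v_x|\le C_*[u(t_0)]_\eta$.*

*(ii) Suppose also that $\delta:=\varepsilon Y(t_0)\le1$. Then $T^*>t_0+3a$, and on $[t_0,t_0+3a]$ we have*
$$\|u(t)\|_{C^\eta}\le C,\qquad \|u(t)-v(t)\|_{C^\eta}\le C\delta. \tag{3.1}$$
*On $(t_0+a,t_0+3a)\times\mathbb T_L$,*
$$u_t-u_{xx}=N(v)+DN(v)(u-v)+\varepsilon\sigma(v)\xi+E. \tag{3.2}$$
*Here $|E(\varphi)|\le C\delta^2\|\varphi\|_{C^2}$ for test functions supported in a box of side at most $2$.*

*Proof.* Replace $\Pi\mathfrak s$ by $Y(t_0)^{-\#\mathfrak s}\Pi\mathfrak s$, and conjugate $\Gamma$ accordingly. The new model is admissible and is bounded by a constant. For this model, $u$ is the reconstruction of the solution of (2.3) with nonlinearity
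$$F(U)=A(U)(\partial U,\partial U)+h_\varepsilon(U)+\delta\sigma(U)\Xi .$$
Let $F_0(U)=A(U)(\partial U,\partial U)$. By (R1) and (R2), we can choose $a$ so that both fixed point maps are $\frac12$-contractions of one fixed ball of $\mathcal D$ on $(t_0,t_0+3a]$. Call their fixed points $U$ and $V$.

The element $V$ takes values in the polynomials, so it does not depend on the model or on $\delta$. It is the Taylor jet of $v$. The heat flow for harmonic maps preserves $M$.

Put $X=\sup_t(t-t_0)^{(1-\eta)/2}\|v_x(t)\|_\infty$, which is bounded by a constant because $V$ lies in the fixed ball. Duhamel's formula gives $X\le C[u(t_0)]_\eta+Ca^{\eta/2}X^2$. For small $a$ this implies the bound on $v_x$. Interior parabolic regularity bounds the higher derivatives. This proves (i).

Since $\varepsilon\le\delta$, we have $\|F(V)-F_0(V)\|_{\mathcal D^-}\le C\delta$. Hence $W=U-V$ satisfies $\|W\|_{\mathcal D}\le C\delta$, and (3.1) follows from (R3).

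Now subtract from $F(U)$ the expression
$$F_0(V)+(DA(V)W)(\partial V,\partial V)+2A(V)(\partial V,\partial W)+\delta\sigma(V)\Xi. \tag{3.3}$$
The remainder is
$$\begin{aligned}&[A(U)-A(V)-DA(V)W](\partial V,\partial V)+2[A(U)-A(V)](\partial V,\partial W)\\&\qquad+A(U)(\partial W,\partial W)+\delta[\sigma(U)-\sigma(V)]\Xi+h_\varepsilon(U).\end{aligned}$$
The first bracket equals $\int_0^1(1-p)D^2A(V+pW)(W,W)\,dp$. By (R1), the remainder therefore has norm at most $C\delta^2$ in $\mathcal D^-$. By (R4), the reconstruction of (3.3) is $N(v)+DN(v)(u-v)+\varepsilon\sigma(v)\xi$. Now (R3) gives (3.2). $\square$

## 4. Deterministic estimates for the rescaled equation

Fix $\kappa\in(0,1/100)$. From now on $\varepsilon$ is smaller than a constant. Set
$$b=\min(1,1/C_*),\qquad\beta=b^2/80,\qquad t_k=ka,\qquad\delta_k=\varepsilon Y(t_k),\qquad\delta_{-1}=0.$$
We also need the following scales:
$$\ell=\lceil\log^2(1/\varepsilon)\rceil,\quad\theta=\varepsilon^{9/10},\quad J=\lceil\varepsilon^{-2+2\kappa}\rceil,\quad s_j=1+2j\ell^2,\quad S=s_J,\quad n=S/a.$$

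**Definition 4.1.** The *accumulated local norm* is
$$\mathcal M=\sum_{k=0}^n\delta_k^2 .$$
We write $\Omega_0$ for the event that $T^*>0$, $[u(0)]_\eta\le b$ and $\mathcal M\le\varepsilon^\kappa$.

The quantity $\mathcal M$ plays the part of the accumulated local $p$-variation of [5]. On $\Omega_0$ every $\delta_k$ with $k\le n$ is at most $\varepsilon^{\kappa/2}$, so steps of equal length are sufficient.

When $t_k<T^*$ and $[u(t_k)]_\eta\le3$, let $v_k$ be the noiseless flow started from $u(t_k)$ at time $t_k$. Fix a smooth $\chi:[0,1]\to[0,1]$ that equals $0$ near $0$ and $1$ near $1$, and put $\chi_k(t)=\chi((t-t_{k+1})/a)$. Define the *coarse curve* by $w=v_0$ on $[t_1,t_2]$ and
$$w=\pi\big((1-\chi_k)v_{k-1}+\chi_kv_k\big)\qquad\text{on }[t_{k+1},t_{k+2}],\ k\ge1.$$
We write
$$e=|w_x|^2,\qquad f=w_t-\tau(w).$$

**Proposition 4.2.** *On $\Omega_0$ we have $T^*>S$, and $[u(t_k)]_\eta\le3$ for all $k\le n$. The curve $w$ is smooth and $M$-valued on $[a,S]\times\mathbb T_L$, and each of its derivatives is bounded by a constant. On $[t_{k+1},t_{k+2}]$,*
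$$\|u(t)-w(t)\|_{C^\eta}+\|f(t)\|_\infty\le C(\delta_{k-1}+\delta_k). \tag{4.1}$$
*Moreover there is a function $g$ with $|g|\le\beta$ such that $\bar e=e-g$ satisfies*
$$\bar e_t-\bar e_{xx}\le-|\tau(w)|^2,\qquad\bar e(a,\cdot)\le1. \tag{4.2}$$

*Proof.* Suppose that $t_k<T^*$ and $[u(t_k)]_\eta\le3$ for all $k\le K$, where $K\le n$. This holds for $K=0$. We prove the assertions on $[t_1,t_{K+2}]$.

By (3.1), the difference $v_k-v_{k-1}$ is bounded by $C(\delta_{k-1}+\delta_k)$ on $[t_k+a/2,t_{k+2}]$. There it solves a linear parabolic system whose coefficients have bounded derivatives. Interior estimates give the same bound, up to a constant, for each of its derivatives on $[t_{k+1},t_{k+2}]$. Since $\pi(v_k)=v_k$, the same is true of $w-v_k$. Thus $w$ takes values in $M$, has bounded derivatives, and satisfies (4.1).

Write $\tau=\tau(w)$. We have
$$e_t=2\langle\nabla_x(\tau+f),w_x\rangle,\qquad e_{xx}=2\langle\nabla_x\tau,w_x\rangle+2|\tau|^2.$$
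It follows that
$$e_t-e_{xx}=-2|\tau|^2-2\langle f,\tau\rangle+2\partial_x\langle f,w_x\rangle\le-|\tau|^2+|f|^2+2\partial_x\langle f,w_x\rangle .$$
Let $g$ solve $g_t-g_{xx}=|f|^2+2\partial_x\langle f,w_x\rangle$ with $g(a,\cdot)=0$. Then (4.2) holds, because $|w_x(a,\cdot)|\le C_*b\le1$.

The heat semigroup $P_t$ satisfies $\|\partial_xP_t\|_{L^\infty\to L^\infty}\le Ct^{-1/2}$. Hence
$$\|g(t)\|_\infty\le\int_a^t\|f(p)\|_\infty^2\,dp+C\int_a^t\frac{\|f(p)\|_\infty}{\sqrt{t-p}}\,dp\le C\mathcal M+C\sqrt{\mathcal M\log n}.$$
For the last term we integrated over each time step and applied Cauchy–Schwarz to the resulting sum. On $\Omega_0$ the right-hand side is at most $\beta$ for small $\varepsilon$.

The maximum principle now gives $e\le1+\beta$. By (4.1), $[u(t_{K+1})]_\eta\le\sqrt{1+\beta}+C\varepsilon^{\kappa/2}\le3$. Also $T^*>t_{K+1}$ by Lemma 3.3. This completes the induction. $\square$

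By (4.2), the function $\mathfrak m(t)=\max_x\bar e(t,x)$ is nonincreasing. We next identify what can prevent it from decreasing.

**Definition 4.3.** For $0\le j<J$ and an integer point $x_0\in\mathbb T_L$, put
$$B(j,x_0)=[s_j,s_j+\ell^2]\times[x_0-\ell,x_0+\ell].$$
This box is *stuck* if $e\ge\beta$ throughout it and $\iint_{B(j,x_0)}|\tau(w)|^2\le\theta^2$. The index $j$ is *quiet* if $\delta_k\le\varepsilon^{99/100}$ for all $k$ with $t_k\in[s_j-1,s_j+\ell^2]$.

**Lemma 4.4.** *On $\Omega_0$, suppose that $\mathfrak m(s_j)\ge4\beta$ and that no box $B(j,x_0)$ is stuck. Then*
$$\mathfrak m(s_{j+1})\le\mathfrak m(s_j)-c\,\theta^2/\ell .$$

*Proof.* For $t\ge s_j$, the function $y=\mathfrak m(s_j)-\bar e$ is nonnegative and satisfies $y_t-y_{xx}\ge|\tau(w)|^2$. Fix $x$ and an integer point $x_0$ within distance one of it. The heat kernel from any point of $B(j,x_0)$ to $(s_{j+1},x)$ is at least $c/\ell$.

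If the integral of $|\t(w)|^2$ over the box exceeds $\theta^2$, then Duhamel's formula gives $y(s_{j+1},x)\ge c\theta^2/\ell$.

Otherwise $e<\beta$ at some point of the box. Since $e_x$ is bounded, at that time we have $e\le2\beta$ on a subinterval of length $c$. There $y\ge\beta$. Hence $y(s_{j+1},x)\ge c\beta/\ell\ge c\theta^2/\ell$. $\square$

## 5. Gaussian estimates

We first bound the accumulated local norm. In [5], Borell's inequality is combined with superadditivity of the Cameron–Martin cost over disjoint intervals. For white noise, that second property takes the simpler form of independence.

**Lemma 5.1.** *We have $P(\mathcal M>\varepsilon^\kappa)\le\exp(-c\varepsilon^{-2+\kappa})$.*

*Proof.* Restrict the model to a box of bounded size. It is a limit of smooth models and has finite moments [6, 16]. Each component in Definition 3.2 is thus a Gaussian polynomial with values in a separable Banach space. Its degree is at most the exponent $p$ attached to it in that definition. By Borell's inequality, the norm of such a polynomial has a tail bounded by $C\exp(-cx^{2/p})$; see [18, Section 5].

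The restricted model depends only on the noise in a bounded neighbourhood of the box. Its law is therefore independent of $L$ when $L$ is large. Covering the circle by $O(L)$ boxes gives
$$E\exp\big(c_0Y(t_k)^2\big)\le CL .$$
For the same reason there is a fixed integer $m_0$ such that the variables $Y(t_k)$ with $k$ in a given residue class modulo $m_0$ are independent. By Hölder's inequality,
$$E\exp\Big(\frac{c_0}{m_0}\sum_{k=0}^nY(t_k)^2\Big)\le(CL)^{(n+1)/m_0}.$$
Since $n\log(CL)=o(\varepsilon^{-2+\kappa})$, Markov's inequality proves the lemma. $\square$

It remains to show that stuck boxes are rare. Condition 1 enters through the following lemma.

**Lemma 5.2.** *Given $K$, there are $\ell_0,\theta_0,\mu>0$ with the following property. Suppose that $L>2\ell_0$ and that a smooth $\gamma:\mathbb T_L\to M$ satisfies*
$$\beta\le|\gamma_x(x_0)|^2\le K,\qquad|\tau(\gamma)|\le\theta_0\ \text{ on }[x_0-\ell_0,x_0+\ell_0]. \tag{5.1}$$
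*Then there is a tangent field $\psi_0$, supported in this interval, with $\|\psi_0\|_{L^2}=1$ and $\langle\mathcal J\psi_0,\psi_0\rangle\ge\mu$. It can be chosen measurably in $\gamma$, with its coordinates in a parallel orthonormal frame taken from a fixed finite family of smooth functions.*

*Proof.* Consider the compact set of triples $(y,X,\mathbf e)$, where $\beta\le|X|^2\le K$ and $\mathbf e$ is an orthonormal frame at $y$. The geodesic with initial velocity $X$ has conjugate points. Its index form is therefore negative on some smooth compactly supported field. Write this field as $\sum_i\phi_i\mathbf e_i$ in the parallel transport of $\mathbf e$, with $\int|\phi|^2=1$. Then
$$-\int|\phi'|^2+\int\sum_{i,j}\phi_i\phi_j\langle R(\mathbf e_i,\gamma_x)\gamma_x,\mathbf e_j\rangle>0 .$$
For a general curve, $(\gamma,\gamma_x,\mathbf e)$ solves the ordinary differential equation $\nabla_x\gamma_x=\tau(\gamma)$, $\nabla_x\mathbf e=0$. The displayed expression thus stays bounded away from zero for nearby initial triples and small $\|\tau(\gamma)\|_\infty$. Take a finite cover, and use a measurable choice of frame at $\gamma(x_0)$. $\square$

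We apply this with $K=9C_*^2$, and put $T=\lceil\mu^{-1}\log(1/\varepsilon)\rceil$.

**Proposition 5.3.** *For each integer $r\ge1$ and each integer point $x_0$, there is an event $\mathcal A(r,x_0)\in\mathcal F_{r+T}$ such that*
$$P(\mathcal A(r,x_0)\mid\mathcal F_r)\le\varepsilon^{1/2}. \tag{5.2}$$
*On $\Omega_0$, this event occurs whenever $j$ is quiet, $B(j,x_0)$ is stuck, and $[r,r+T]\subset[s_j,s_j+\ell^2]$.*

*Proof.* We test the equation against a growing solution of the linearised equation. This produces a Gaussian variable of large variance, which has to be small if the box is stuck.

**Step 1. The test function.** Consider the event on which $T^*>r+1$ and $[u(r-2a)]_\eta\le3$. On it, let $\gamma$ be the noiseless evolution of $u(r-2a)$ for time $2a$. This curve is $\mathcal F_r$-measurable and $M$-valued, and its derivatives are bounded. On $\Omega_0$ it equals $w(r,\cdot)$. Let $\mathcal B\in\mathcal F_{r+1}$ be the part of this event on which $\gamma$ satisfies (5.1). The rest of the construction takes place on $\mathcal B$.

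Take $\psi_0$ from Lemma 5.2, and put
$$\psi_p=e^{p\mathcal J}\psi_0,\qquad\Sigma=\|\psi_T\|_{L^2}.$$
The spectrum of $\mathcal J$ is bounded above by a constant $\Lambda\ge0$. By the spectral theorem, $\log\|\psi_p\|_{L^2}$ is convex in $p$, and its derivative at zero is at least $\mu$. Therefore
$$\Sigma\ge e^{\mu T}\ge\varepsilon^{-1},\qquad e^{-\Lambda(T-p)}\Sigma\le\|\psi_p\|_{L^2}\le\Sigma\quad(0\le p\le T). \tag{5.3}$$

For fixed $i$ and $p\ge1$, we have $\|\mathcal J^i\psi_p\|_{L^2}\le C\|\psi_{p-1}\|_{L^2}$. For $p\le1$ this norm is bounded by a constant. Elliptic regularity and Sobolev embedding now bound the space-time $C^2$ norm of $\psi$ by $C\Sigma$ for $p\le T$, and by $C$ for $p\le1$.

Kato's inequality gives $|\mathcal J^i\psi_p|\le e^{Cp}P_p|\mathcal J^i\psi_0|$. Use this for $i=0,1,2$, and interpolate for the intermediate derivatives. Outside $I_0=[x_0-\ell/2,x_0+\ell/2]$, the $C^2$ norm of $\psi$ is then at most
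$$C\exp(CT-c\ell^2/T)\le\varepsilon^{10}. \tag{5.4}$$

Choose a smooth $\rho:\mathbb R\to[0,1]$, supported in $(r,r+T)$, equal to one on $[r+1,r+T-1]$, and with uniformly bounded derivatives. Set
$$\Phi(t,x)=\rho(t)\psi_{r+T-t}(x),\qquad z=u-\gamma .$$

**Step 2. The event.** Below, $\langle\cdot,\cdot\rangle$ denotes the space-time pairing. Write $\langle z,\rho'\psi_{r+T-t}\rangle=H_1+H_2$, where $H_1$ is the integral over $[r,r+1]$ and $H_2$ the integral over $[r+T-1,r+T]$. Define
$$G=\varepsilon\langle\sigma(\gamma)\xi,\Phi\rangle+\langle\tau(\gamma),\Phi\rangle+H_1,\qquad\mathcal A(r,x_0)=\mathcal B\cap\{|G|\le\varepsilon^{31/20}\Sigma\}.$$
The objects $\gamma,\Phi,\Sigma$ and $H_1$ are $\mathcal F_{r+1}$-measurable. Conditionally on $\mathcal F_{r+1}$, the variable $G$ is therefore Gaussian. Since $\Phi$ is tangent, Condition 2 and (5.3) show that its variance is at least
$$c\varepsilon^2\int_{r+1}^{r+2}\|\psi_{r+T-t}\|_{L^2}^2\,dt\ge c\varepsilon^2\Sigma^2 .$$
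Whatever the conditional mean, the conditional probability of $\mathcal A(r,x_0)$ is at most $C\varepsilon^{11/20}$. This proves (5.2).

**Step 3. In a stuck box the solution barely moves.** Work on $\Omega_0$, with $j$ quiet, $B(j,x_0)$ stuck and $[r,r+T]\subset[s_j,s_j+\ell^2]$. The function $\tau(w)$ has bounded derivatives and $L^2$ norm at most $\theta$ on the box. It is therefore bounded by $\theta_0$ there, and $\mathcal B$ occurs.

Let $I=[x_0-\ell,x_0+\ell]$. From $w_t=\tau(w)+f$ and (4.1), for $t\in[r,r+T]$,
$$\|w(t)-\gamma\|_{L^2(I)}\le\sqrt T\,\theta+CT\sqrt\ell\,\varepsilon^{99/100}\le C\ell\theta .$$
By (3.1) and (4.1), the function $q_k=v_k-\gamma$ obeys the same bound for $t\in[t_{k+1},t_{k+3}]\cap[r,r+T]$. All its derivatives are bounded there. Interpolate between $L^2$ and a sufficiently high $C^i$ norm, on boxes with sides between $a$ and $2$. For these times and for $x\in I$ we obtain
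$$\|q_k\|_{C^2}\le C(\ell\theta)^{19/20}\le\varepsilon^{4/5},\qquad|z|\le C\varepsilon^{4/5}. \tag{5.5}$$

**Step 4. The linearised equation.** Define a distribution $\widetilde E$ on $(r,r+T)\times\mathbb T_L$ by
$$z_t=\tau(\gamma)+\mathcal Lz+\varepsilon\sigma(\gamma)\xi+\widetilde E. \tag{5.6}$$
Let $E_k$ be the error in (3.2) for $t_0=t_k$. For $t\in(t_{k+1},t_{k+3})$ we have
$$\begin{aligned}\widetilde E={}&[N(v_k)-N(\gamma)-DN(\gamma)q_k]+[DN(v_k)-DN(\gamma)](u-v_k)\\&+\varepsilon[\sigma(v_k)-\sigma(\gamma)]\xi+E_k .\end{aligned}$$
Test this against $\varphi$ with $\|\varphi\|_{C^2}\le1$, supported in a box of side at most $2$ within that time interval. Let $\varpi$ be the $C^2$ norm of $q_k$ on the box.

The first term is $O(\varpi^2)$ by Taylor's formula. The second is $O(\varpi\delta_k)$, by (3.1) and an integration by parts. The third is $O(\varpi\delta_k)$, because $Y(t_k)$ bounds $\xi$ on $C^2$ test functions. The last is $O(\delta_k^2)$.

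The total is thus $O(\varepsilon^{8/5})$ for boxes above $I$, and $O(1)$ for all other boxes. Decompose $\Phi$ by a partition of unity, and use (5.4) outside $I_0$. This gives
$$|\widetilde E(\Phi)|\le CT\ell\,\varepsilon^{8/5}\Sigma+CTL\,\varepsilon^{10}. \tag{5.7}$$

Now test (5.6) against $\Phi$. We have $\Phi_t=\rho'\psi_{r+T-t}-\mathcal J\Phi$. By (2.1), the terms containing $\mathcal J\Phi$ cancel, and we are left with
$$G=-H_2-\widetilde E(\Phi)-\langle z^\perp,\mathcal L^*\Phi\rangle .$$
Here $z^\perp$ is the component of $z$ normal to $M$ at $\gamma$.

Both $u$ and $\gamma$ lie on $M$, so $|z^\perp|\le C|z|^2$. By (5.4) and (5.5), the last term therefore satisfies the bound (5.7) as well. The term $H_2$ involves only $\psi_p$ with $p\le1$, so $|H_2|\le C\ell\varepsilon^{4/5}+CL\varepsilon^{10}$. Since $\Sigma\ge\varepsilon^{-1}$, we conclude that
$$|G|\le CT\ell\,\varepsilon^{8/5}\Sigma\le\varepsilon^{31/20}\Sigma .$$
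Hence $\mathcal A(r,x_0)$ occurs. $\square$

**Corollary 5.4.** *There is an event of probability at least $1-2^{-J}$ on whose intersection with $\Omega_0$ at least $J/2$ indices $j$ have no stuck box.*

*Proof.* For small $\varepsilon$ we have $5T\le\ell^2$. Put
$$\mathcal A_j=\bigcup_{x_0}\bigcap_{i=0}^4\mathcal A(s_j+iT,x_0)\in\mathcal F_{s_{j+1}} .$$
By (5.2), $P(\mathcal A_j\mid\mathcal F_{s_j})\le L\varepsilon^{5/2}=\varepsilon^{1/2}\le2^{-8}$. The probability that at least $J/4$ of these events occur is therefore at most $2^J2^{-2J}=2^{-J}$.

On $\Omega_0$, the number of $k\le n$ with $\delta_k>\varepsilon^{99/100}$ is at most
$$\mathcal M\,\varepsilon^{-198/100}\le\varepsilon^{\kappa-198/100}\le J/4 .$$
Each such $k$ affects at most one index $j$. So all but $J/4$ indices are quiet. By Proposition 5.3, a quiet index for which $\mathcal A_j$ fails has no stuck box. $\square$

## 6. The tail behavior of the Hölder norm

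We return to the original variables. For a loop $u:\mathbb T_1\to M$, let $Q_\lambda(u)=[u(\lambda\,\cdot)]_\eta$, computed on $\mathbb T_{1/\lambda}$. Directly from the definition,
$$Q_\lambda(u)\le\lambda^\eta[u]_\eta,\qquad Q_{2\lambda}(u)\le2Q_\lambda(u),\qquad[u]_\eta\le\lambda^{-\eta}\max\big(Q_\lambda(u),\operatorname{diam}M\big). \tag{6.1}$$
Define the event
$$\mathcal E(s,\lambda)=\{T^*>s,\ Q_\lambda(u(s))\le b\}.$$

**Proposition 6.1.** *There are $\lambda_0>0$ and $C_0$ with the following property. For every dyadic $\lambda\le\lambda_0$ there is a deterministic $\Delta\in[\lambda^2,\lambda]$ such that, for each $s\ge0$, the statements*
$$T^*>s+\Delta,\qquad\sup_{s\le t\le s+\Delta}Q_\lambda(u(t))\le C_0,\qquad Q_\lambda(u(s+\Delta))\le b/2$$
*hold on $\mathcal E(s,\lambda)$ outside an event of probability $p(\lambda):=\exp(-\lambda^{-1+2\kappa})$.*

*Proof.* Take $\Delta=\lambda^2S$ and rescale as in Section 3. Since $1\le S\le\varepsilon^{-2}$, we have $\lambda^2\le\Delta\le\lambda$. Discard the exceptional events of Lemma 5.1 and Corollary 5.4. Their total probability is at most $\exp(-c\varepsilon^{-2+\kappa})+2^{-J}\le p(\lambda)$. What is left of $\mathcal E(s,\lambda)$ lies in $\Omega_0$, so the first two statements follow from Proposition 4.2 and (3.1).

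Suppose that $\mathfrak m(S)\ge4\beta$. Since $\mathfrak m$ is nonincreasing, Lemma 4.4 then applies to at least $J/2$ indices. It gives
$$\mathfrak m(S)\le1-cJ\theta^2/\ell\le1-c\,\varepsilon^{-1/5+2\kappa}/\ell,$$
which is negative for small $\varepsilon$. This is a contradiction.

Hence $e(S,\cdot)\le5\beta=b^2/16$. By (4.1), the rescaled solution at time $S$ has seminorm at most $b/4+C\varepsilon^{\kappa/2}\le b/2$. $\square$

**Theorem 6.2** (Global existence and tail estimate). *Assume Conditions 1 and 2, and let $\eta\in(0,1/2)$. Every solution of (1.1) satisfies $T^*=\infty$ almost surely. For each $r\in(0,1/\eta)$ there is a constant $C$, independent of the initial loop, such that*
$$P\Big(\sup_{t\le s\le t+1}[u(s)]_\eta>R\Big)\le\exp(-R^r)$$
*for all $t>0$ and $R\ge C(1+t^{-\eta})$.*

*Proof.* Choose $\kappa\in(0,1/100)$ with $(1-3\kappa)/\eta>r$. By (6.1), the conclusion of Proposition 6.1 implies both $\mathcal E(s+\Delta,\lambda)$ and $\mathcal E(s+\Delta,2\lambda)$. We may therefore repeat the proposition at the same scale or at twice that scale.

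Fix $s\ge0$, a dyadic $\lambda\le\lambda_0$ and an integer $i\ge1$. Starting from $\mathcal E(s,2^{-i}\lambda)$, apply the proposition successively at the scales $2^{-i}\lambda,\dots,\lambda/2$. This takes a deterministic time of at most $\lambda$. Then apply it at scale $\lambda$ until time $s+2$, which takes at most $3\lambda^{-2}$ further steps. We find that
$$T^*>s+2\qquad\text{and}\qquad\sup_{s+\lambda\le t\le s+2}Q_\lambda(u(t))\le C_0 \tag{6.2}$$
hold on $\mathcal E(s,2^{-i}\lambda)$ outside an event of probability at most
$$\sum_{k\ge1}p(2^{-k}\lambda)+3\lambda^{-2}p(\lambda)\le\exp(-\lambda^{-1+3\kappa}). \tag{6.3}$$
We have decreased $\lambda_0$ if necessary.

The bound (6.3) does not depend on $i$. By (6.1), the indicator of $\mathcal E(s,2^{-i}\lambda)$ converges to that of $\{T^*>s\}$ as $i\to\infty$. So (6.3) bounds the probability that $T^*>s$ and (6.2) fails.

Letting $\lambda\to0$ gives $P(s<T^*\le s+2)=0$ for every $s\ge0$. Since $T^*>0$ almost surely, it follows that $T^*=\infty$ almost surely.

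Finally, let $\lambda\le\min(t,\lambda_0)$ be dyadic and take $s=t-\lambda$. By (6.1)–(6.3),
$$P\Big(\sup_{t\le s'\le t+1}[u(s')]_\eta>C_1\lambda^{-\eta}\Big)\le\exp(-\lambda^{-1+3\kappa}),$$
where $C_1=\max(C_0,\operatorname{diam}M)$. Given $R$, choose the smallest dyadic $\lambda$ with $C_1\lambda^{-\eta}\le R$. If $R\ge C(1+t^{-\eta})$ with $C$ large, then $\lambda\le\min(t,\lambda_0)$ and $\lambda^{-1+3\kappa}\ge R^r$. $\square$

**Corollary 6.3.** *Under the same assumptions, for every $p\ge1$ and $t>0$,*
$$\sup_{u(0)}E\sup_{t\le s\le t+1}[u(s)]_\eta^p\le C_p(1+t^{-p\eta}).$$
*The process has an invariant probability measure. Every invariant probability measure gives the set $\{[u]_\eta>R\}$ mass at most $\exp(-R^r)$, for each $r<1/\eta$ and all large $R$.*

*Proof.* The moment bound follows by integrating the tail estimate. The last assertion follows from its uniformity in the initial loop.

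For existence, work on the Polish space of $M$-valued loops that are $C^\eta$ limits of smooth loops. The solution of (2.3) depends continuously on its initial condition, so non-explosion makes the process Feller. Start it from a constant loop and apply Theorem 6.2 with an exponent $\eta'\in(\eta,1/2)$. The laws of $u(t)$, $t\ge1$, are then tight, and the Krylov–Bogoliubov theorem applies. $\square$

**Remark 6.4.** The uniform estimate needs some geometric hypothesis. On a flat torus or a compact hyperbolic manifold, the homotopy class of the loop is conserved and can force its Hölder norm to be arbitrarily large. This obstructs uniformity in the initial loop, but says nothing against non-explosion for such targets.

## References

1. B. Bringmann and S. Cao. Global well-posedness of the dynamical sine-Gordon model up to $6\pi$. *Ann. Probab.* 54 (2026), 1564–1607.
2. Y. Bruned, A. Chandra, I. Chevyrev and M. Hairer. Renormalising SPDEs in regularity structures. *J. Eur. Math. Soc.* 23 (2021), 869–947.
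3. Y. Bruned, F. Gabriel, M. Hairer and L. Zambotti. Geometric stochastic heat equations. *J. Amer. Math. Soc.* 35 (2022), 1–80.
4. Y. Bruned, M. Hairer and L. Zambotti. Algebraic renormalisation of regularity structures. *Invent. Math.* 215 (2019), 1039–1156.
5. T. Cass, C. Litterer and T. Lyons. Integrability and tail estimates for Gaussian rough differential equations. *Ann. Probab.* 41 (2013), 3026–3050.
6. A. Chandra and M. Hairer. An analytic BPHZ theorem for regularity structures. arXiv:1612.08138.
7. A. Chandra, G. de Lima Feltes and H. Weber. A priori bounds for the generalised parabolic Anderson model. *Comm. Pure Appl. Math.* 79 (2026), 1315–1394.
8. J. Eells and J. H. Sampson. Harmonic mappings of Riemannian manifolds. *Amer. J. Math.* 86 (1964), 109–160.
9. I. Chevyrev and M. Gubinelli. Large field problem in coercive singular PDEs. Preprint, 2025.
10. S. Esquivel and F. Schwarzfischer. A priori bounds for the generalized parabolic Anderson model in the full subcritical regime. arXiv:2608.22911.
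11. T. Funaki. A stochastic partial differential equation with values in a manifold. *J. Funct. Anal.* 109 (1992), 257–288.
12. M. Hairer. A theory of regularity structures. *Invent. Math.* 198 (2014), 269–504.
13. M. Hairer. The motion of a random string. arXiv:1605.02192.
14. M. Hairer and É. Pardoux. A Wong–Zakai theorem for stochastic PDEs. *J. Math. Soc. Japan* 67 (2015), 1551–1604.
15. M. Hairer and T. Rosati. Spectral gap for projective processes of linear SPDEs. arXiv:2307.07472.
16. M. Hairer and R. Steele. The BPHZ theorem for regularity structures via the spectral gap inequality. *Arch. Ration. Mech. Anal.* 248 (2024).
17. Y. Kifer. The exit problem for small random perturbations of dynamical systems with a hyperbolic fixed point. *Israel J. Math.* 40 (1981), 74–96.
18. M. Ledoux. Isoperimetry and Gaussian analysis. In *Lectures on Probability Theory and Statistics*, Lecture Notes in Math. 1648, Springer, 1996.
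19. S. B. Myers. Riemannian manifolds with positive mean curvature. *Duke Math. J.* 8 (1941), 401–404.
20. S. K. Ottarsson. Closed geodesics on Riemannian manifolds via the heat flow. *J. Geom. Phys.* 2 (1985), 49–72.
21. M. Röckner, B. Wu, R. Zhu and X. Zhu. Stochastic heat equations with values in a manifold via Dirichlet forms. *SIAM J. Math. Anal.* 52 (2020), 2237–2274.
22. J. Sauer and R. Steele. Pathwise global-in-time existence for the generalised KPZ equation in the full subcritical regime. arXiv:2609.09096.
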